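\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\pp}{\mathsf p}
\newcommand{\hk}{\mathsf g}
\newcommand{\rr}{\mathsf r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
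\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sin}{S^{\rm in}}
\newcommand{\Sout}{S^{\rm out}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cov}{Cov}

\title[Critical and supercritical planar RWRE]{The critical and supercritical regimes of planar random walks in space-time random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the tails of random walks in space-time random environments in $2+1$ dimensions, at the critical scale and beyond it. The results come from a universality theorem for products of i.i.d.\ local nonnegative random matrices on $\Z^2$ that are close to stochastic ones. Unless mass is exactly conserved forwards or backwards in time, the variance of such a product grows at a positive rate $1/N$. We prove that on the time scale $N$ the product converges to the critical $2d$ stochastic heat flow, and that it then decays exponentially at a rate of exact order $1/N$. No sign or non-degeneracy condition is imposed on the pair potential.

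For random walks, we obtain the critical scale, the order of the gap between the quenched and annealed rate functions at small velocities, and a criterion for strict inequality at arbitrary velocities. For the averaging process on $\Z^2$, the critical distance is $t/(\log t)^{1/4}$, with an explicit direction-dependent constant.

The proof is a renormalization argument in which all cumulants up to order four are controlled by one scalar quantity.
\end{abstract}

\maketitle

\section{Introduction, model and main results}

Let $K_1,K_2,\dots$ be independent copies of a random stochastic matrix $K$ on $\Z^2$ with a translation invariant law. They define a random walk $(X_n)$ in a space-time random environment (RWRE): given $\omega=(K_n)$, the $n$-th step leads from $x$ to $y$ with probability $K_n(x,y)$. We write $\mathsf P^\omega$ for the quenched law of the walk started at $0$, and $\P,\E$ for probability and expectation over $\omega$. The annealed walk has i.i.d.\ steps. Its log-Laplace transform, tilted velocity and rate function are
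\[
\Lambda(\theta)=\log\sum_y\E K(0,y)\,e^{\theta\cdot y},\qquad v_\theta=\nabla\Lambda(\theta),\qquad I_a(v_\theta)=\theta\cdot v_\theta-\Lambda(\theta).
\]
The quenched probability of reaching a point near $nv_\theta$, with the annealed cost removed, is a product of $n$ independent copies of
\begin{equation}\label{eq:tilt}
A^\theta(x,y)=K(x,y)\,e^{\theta\cdot(y-x)-\Lambda(\theta)}.
\end{equation}

\subsection{Fluctuation regimes}
Three regimes are expected. For very small $\theta$ the product is close to its mean. At a critical size of $\theta$ it has a random scaling limit. For larger $\theta$ it is typically exponentially smaller than its mean.

In one space dimension the critical limit is the multiplicative stochastic heat equation \cite{Par}. Drillick, Parekh and Sau \cite{DPS} showed that for the averaging process a cancellation moves the critical distance from $t^{3/4}$ to $t^{7/8}$. They asked for the critical and supercritical behavior in higher dimensions, for that process and for general RWREs. We answer this question in the plane.

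In two dimensions, Le Doussal and Thiery \cite{LDT} predicted the critical distance $t/\sqrt{\log t}$, and the subcritical regime was analyzed in \cite{DP}. The expected critical limit is the \emph{critical $2d$ stochastic heat flow} (SHF) of Caravenna, Sun and Zygouras \cite{CSZ}. Drillick, Hou and Parekh \cite{DHP} recently proved convergence to it for a broad class of flows with a nonnegative pair potential. In the supercritical regime, Yilmaz and Zeitouni \cite{YZ} proved for i.i.d.\ environments that the quenched and annealed rate functions differ on a punctured neighborhood of the typical velocity.

\subsection{Linear flows and their critical time}
We work in a class containing both \eqref{eq:tilt} and directed polymers.

\begin{definition}\label{def:flow}
A \emph{linear flow} is a sequence $A_1,A_2,\dots$ of independent copies of a nonnegative random matrix $A$ on $\Z^2$, with a translation invariant law, such that $\pp(y)=\E A(0,y)$ is a probability distribution. It is called:
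\begin{itemize}
\item \emph{aperiodic} if differences of points in the support of $\pp$ generate $\Z^2$;
\item \emph{conservative} if $\sum_yA(0,y)=1$ a.s., or if $\sum_xA(x,0)=1$ a.s.;
\item \emph{local}, with constants $c_0,C_0>0$, if $\|A(0,y)\|_{L^4(\P)}\le C_0e^{-c_0|y|}$ and, for each $R\ge1$, there is a random matrix $0\le A^R\le A$ such that
\[
\sup_{x,y}\|A(x,y)-A^R(x,y)\|_{L^4(\P)}\le C_0e^{-c_0R}
\]
and the rows of $A^R$ indexed by any two sets at distance greater than $R$ are independent.
\end{itemize}
\end{definition}

Locality holds, for instance, for matrices with bounded jumps, fourth moments and a finite range of dependence. Put $A_{m,n}=A_{m+1}\cdots A_n$ and
\begin{equation}\label{eq:defN}
W_n(x)=\sum_yA_{0,n}(x,y),\qquad \fm(n)=\sum_x\Cov\big(W_n(0),W_n(x)\big),\qquad \frac1N=\limsup_{n\to\infty}\frac1n\log\fm(n).
\end{equation}
We call $N$ the \emph{critical time}. For a conservative flow, $\fm$ vanishes identically. We consider families of flows indexed by a parameter $\eps\to0$, which may be a vector.

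\begin{assumption}\label{ass}
\begin{enumerate}[(i)]
\item The flows $A^\eps$ are local with common constants, and none is conservative.
\item As $\eps\to0$, the joint moments of order at most four of the entries of $A^\eps$ converge to those of a local stochastic matrix $K$.
\item $K$ is aperiodic, and $K(0,\cdot)$ is not almost surely a point mass.
\end{enumerate}
\end{assumption}

The limit $K$ may be deterministic, as for polymers at high temperature, or random, as for \eqref{eq:tilt}.

\subsection{Averaging process}\label{sec:avg}
Give each edge of $\Z^2$ a Poisson clock of rate one. When a clock rings, the masses at the two ends of the edge are replaced by their mean. Let $K(x,\cdot)$ be the profile at time one produced by a unit mass at $x$. It is the quenched law of a particle that crosses a ringing edge with probability $1/2$. Here $\Lambda(\theta)=\sum_i(\cosh\theta_i-1)$.

This matrix is local, with $c_0$ as large as we wish. Indeed, for $R\ge8$ let $K^R(x,y)$ count only trajectories that stay within distance $R/4$ of $x$, and put $K^R=0$ for $R<8$. Then $0\le K-K^R\le1$, and the annealed exit probability decays faster than exponentially. Condition (iii) clearly holds.

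\subsection{Main results}

\subsubsection{Critical regime}
Let $v$ and $\Sigma$ be the mean and covariance matrix of $\pp$. At macroscopic time $s$, attach to $x\in\Z^2$ the cell
\[
\mathcal C_s(x)=(N\Sigma)^{-1/2}\big(x-sNv+[0,1)^2\big),\qquad\text{of area}\quad \alpha=\big(N\sqrt{\det\Sigma}\big)^{-1}.
\]
For $\xi\in\mathcal C_s(x)$ and $\zeta\in\mathcal C_t(y)$, define
\begin{equation}\label{eq:field}
\cA_{s,t}(\xi,\zeta)=\alpha^{-1}A_{\lfloor sN\rfloor,\lfloor tN\rfloor}(x,y),\qquad
\cZ^\eps_{s,t}(\phi,\psi)=\iint\phi(\xi)\,\cA_{s,t}(\xi,\zeta)\,\psi(\zeta)\,\dd\xi\,\dd\zeta .
\end{equation}
Let $\cZ$ be the SHF of \cite{CSZ} whose parameter $\vartheta$ equals Euler's constant $\gamma_E$. We scale its space variable and mass so that its mean is the standard heat kernel $\hk_{t-s}$.

\begin{theorem}\label{thm:critical}
Under Assumption \ref{ass}, the critical time is finite and positive for small $\eps$, and $N\to\infty$. Moreover,
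\[
\cZ^\eps_{s,t}(\phi,\psi)\Longrightarrow\cZ_{s,t}(\phi,\psi)\qquad(\eps\to0),
\]
jointly for any finite number of times $0\le s<t$, continuous integrable $\phi$, and bounded continuous $\psi$.
\end{theorem}

Nothing has to be tuned in this statement. By the scaling covariance of the SHF, a time unit asymptotic to $\varkappa N$ gives the parameter $\gamma_E+\log\varkappa$.

\subsubsection{Non-critical regimes}
Let $\overline W_n$ be the average of $W_n(x)$ over $|x|\le\sqrt n$.

\begin{theorem}\label{thm:off}
Under Assumption \ref{ass}, the following hold.
\begin{enumerate}[(a)]
\item If $n=n_\eps\to\infty$ and $n/N\to0$, then $\overline W_n\to1$ in $L^2$.
\item There are $c,C>0$ such that, for all small $\eps$ and all $n\ge N$,
\[
\E\big[W_n(0)^{1/2}\big]+\E\big[\overline W_n^{\,1/2}\big]\le Ce^{-cn/N}.
\]
\item For each $\eta>0$ there is $C_\eta$ such that, for all small $\eps$ and all $n\ge N$,
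\[
\P\big(\overline W_n\ge e^{-C_\eta n/N}\big)\ge1-\eta .
\]
\end{enumerate}
\end{theorem}

Thus $-\log\overline W_n$ has exact order $n/N$ in the whole supercritical regime. A comparison argument extends the exponential decay to flows that are far from stochastic.

\begin{corollary}\label{cor:all}
For every local, aperiodic, non-conservative linear flow on $\Z^2$ there are $c,C>0$ such that $\E[W_n(0)^{1/2}]\le Ce^{-cn}$ for all $n$.
\end{corollary}

\subsubsection{Random walks}
Let $N_\theta$ be the critical time of \eqref{eq:tilt}, and set
\[
I_q(v)=-\lim_{\delta\downarrow0}\limsup_{n\to\infty}\frac1n\log\mathsf P^\omega(|X_n-nv|\le\delta n).
\]
This is the quenched rate function whenever a quenched large deviation principle holds. For a unit vector $e$, let $p\ge1$ and $q\ge0$ be the smallest integers for which
\[
\sum_yK(0,y)(e\cdot y)^p\qquad\text{and}\qquad\sum_xK(x,0)(e\cdot x)^q
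\]
are, respectively, not almost surely constant.

\begin{theorem}\label{thm:rwre}
Let $K$ be a local stochastic matrix satisfying Assumption \ref{ass}(iii).
\begin{enumerate}[(a)]
\item Theorems \ref{thm:critical} and \ref{thm:off} apply as $\theta\to0$ through non-conservative tilts. There are $c,C>0$ such that, for each small such $\theta$, almost surely
\[
c/N_\theta\le I_q(v_\theta)-I_a(v_\theta)\le C/N_\theta .
\]
\item For any $\theta$ such that $A^\theta$ is local and not conservative, $I_q(v_\theta)>I_a(v_\theta)$ almost surely.
\item If $p,q<\infty$, then $A^{\beta e}$ is not conservative for small $\beta>0$, and there is $\Gamma(e)\in(0,\infty)$ such that, with $\Sigma_0=\nabla^2\Lambda(0)$,
\[
\log N_{\beta e}\sim\frac{4\pi\sqrt{\det\Sigma_0}}{\Gamma(e)\,\beta^{2(p+q)}}\qquad(\beta\downarrow0).
\]
\end{enumerate}
\end{theorem}

At time $t$, the SHF therefore appears at a distance of order $t(\log t)^{-1/(2p+2q)}$ from the typical position. The case $p=1$, $q=0$ is the prediction of \cite{LDT}. For the averaging process everything is explicit.

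\begin{theorem}\label{thm:avg}
For the averaging process on $\Z^2$ and $\theta\ne0$, the matrix $A^\theta$ is not conservative. In particular, $I_q(v)>I_a(v)$ a.s.\ for every $v\neq0$. The number $1/N_\theta$ is the unique $\lambda>0$ for which the $2\times2$ matrix
\begin{equation}\label{eq:H}
H_{ij}(\lambda)=\int_{[-\pi,\pi]^2}\frac{(\cosh\theta_i-\cos k_i)(\cosh\theta_j-\cos k_j)}{\lambda+2\sum_l\cosh\theta_l\,(1-\cos k_l)}\,\frac{\dd k}{(2\pi)^2}
\end{equation}
has largest eigenvalue one. If $\theta=|\theta|(\cos\varphi,\sin\varphi)\to0$, then
\begin{equation}\label{eq:avgN}
\log N_\theta\sim\frac{16\pi}{|\theta|^4\,\sigma(\varphi)},\qquad \sigma(\varphi)=1+\frac{\pi}{3\pi-4}\cos^2(2\varphi).
\end{equation}
\end{theorem}

The critical distance is thus asymptotic to $2t\,\big(\pi/(\sigma(\varphi)\log t)\big)^{1/4}$. It depends on the direction, although the diffusion matrix is the identity.

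\subsection{Further remarks and technical challenges}

\subsubsection{Comparison with earlier work}
The closest result to Theorem \ref{thm:critical} is \cite{DHP}, which also treats continuum models that we do not consider. On the lattice, it requires a finite range of dependence and a representation of the moments with a nonnegative pair potential of size $O(1/\log N)$. The coupling is then tuned through a principal eigenvalue. For the averaging process, the natural potential changes sign and has size $|\theta|^2\asymp(\log N)^{-1/2}$. The effective interaction, of size $|\theta|^4$, is what remains after a cancellation like the one in \cite{DPS}. Theorem \ref{thm:critical} allows cancellations of any order.

For the simple random walk polymer with i.i.d.\ weights, the order of the decay rate in Theorem \ref{thm:off} is due to Berger, Caravenna and Turchi \cite{BCT}, after \cite{Lac,BL}. We use their extinction theorem for the SHF as an input. Theorem \ref{thm:rwre} turns the planar inequality of \cite{YZ} into a two-sided estimate, and it removes the restriction to small velocities from the strict inequality.

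\subsubsection{Proof strategy}
We do not compute any moment beyond the second. Instead, we follow the cumulants of $\cA_{s,s+h}$ as $h$ increases, in a norm that is invariant under diffusive scaling. The linearized change of scale is a contraction, except for the total integral of the second cumulant. That integral is $\fm$, which we compute exactly. It follows that the cumulants stay small up to the critical time, and that the second cumulant has a universal limit. A Lindeberg exchange of time blocks then compares any flow with the polymer of \cite{CSZ}.

Several ideas have known origins. Renormalization of cumulants was used for RWRE in the bulk by Bricmont and Kupiainen \cite{BK}. Lindeberg arguments for the SHF appear in \cite{CSZ}, and the exchange of whole time blocks is due to Tsai \cite{Tsai}. The fractional moment argument follows \cite{CV,Lac,BCT}. The comparison behind Corollary \ref{cor:all} is in the spirit of the monotonicity in \cite{CY}. The renewal equation for squared gradients adapts \cite{Sau,DPS}.

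\subsubsection{Further questions}
We prove convergence of finite-dimensional distributions only. We do not identify the leading constant of $-\log\overline W_n$ or its fluctuations. The critical regime in dimensions $d\ge3$ is not addressed.

\subsection*{Organization of the paper}
Section \ref{sec:moments} introduces the cumulants and their norms. Section \ref{sec:second} treats the second moment, and Section \ref{sec:higher} contains the renormalization argument. Theorem \ref{thm:critical} is proved in Section \ref{sec:fdd}, and Theorem \ref{thm:off} and Corollary \ref{cor:all} in Section \ref{sec:off}. Section \ref{sec:rw} deals with random walks.

\section{Moment representation: cumulants and gap process}\label{sec:moments}

Assumption \ref{ass} is in force until Section \ref{sec:rw}. We usually omit $\eps$, and $\eps=0$ refers to $K$. Constants do not depend on $\eps$, which is always small enough. Set $P(x,y)=\pp(y-x)$. The distributions $\pp$ have uniform exponential tails and an aperiodic limit. Hence the local central limit theorem holds uniformly in $\eps$, and so do the classical bounds
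\begin{equation}\label{eq:rw}
P^n(0,y)\le C_M\,n^{-1}e^{-M|y-nv|/\sqrt n}\quad(n\ge n(M)),\qquad \|\nabla^2P^nF\|_\infty\le Cn^{-1}\|F\|_\infty .
\end{equation}
Here $M$ is arbitrary and $\nabla^2$ stands for all second differences. The second bound also holds for tensor powers of $P$.

\subsection{Cumulants}
For $k\le4$ and $\x,\y\in(\Z^2)^k$, let $Q_k^n(\x,\y)$ and $\kappa_k^n(\x,\y)$ be the joint moment and the joint cumulant of the variables $A_{0,n}(x_i,y_i)$. Then $Q_k=\sum_\pi\kappa_\pi$, where $\pi$ runs over partitions of $\{1,\dots,k\}$ and $\kappa_\pi=\bigotimes_{B\in\pi}\kappa_{|B|}$.

Split a time interval $J$ into consecutive intervals $J_1,\dots,J_L$. By independence, the moment operators multiply. Grouping terms according to the join of the partitions gives
\begin{equation}\label{eq:diagrams}
\kappa_k[J]=\sum_{\pi_1\vee\dots\vee\pi_L=\{\{1,\dots,k\}\}}\kappa_{\pi_1}[J_1]\cdots\kappa_{\pi_L}[J_L].
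\end{equation}
We call the summands \emph{diagrams}. Write $\diam(\x,\y)$ for the diameter of the set of all $2k$ points. A diagram is connected, so the diameter of all its points is at most the sum of the diameters of its factors.

\begin{lemma}\label{lem:decay}
There is $c>0$, independent of $n$, such that $|\kappa_k^n|\le C_ne^{-c\diam}$ and
\[
\sup_{\x,\y}e^{c\diam(\x,\y)}\big|\kappa_k^{n,\eps}(\x,\y)-\kappa_k^{n,0}(\x,\y)\big|\to0\qquad(\eps\to0).
\]
\end{lemma}

\begin{proof}
Take $n=1$ and $\Delta=\diam(\x,\y)\ge7$. If $|x_i-y_i|\ge\Delta/4$ for some $i$, use H\"older's inequality. Otherwise the points $x_i$ split into two groups at distance at least $\Delta/6$. The cumulant then vanishes when $A$ is replaced by $A^{\Delta/7}$, and this replacement costs $Ce^{-c\Delta}$. For general $n$, use \eqref{eq:diagrams} and spend half of the exponent on summing over intermediate points. The convergence follows by dominated convergence and translation invariance, after reducing $c$.
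\end{proof}

\subsection{Rescaled kernels}
The kernels \eqref{eq:field} satisfy $\cA_{s,t}\cA_{t,u}=\cA_{s,u}$ and are independent over disjoint intervals. Denote their moments and cumulants by $Q_k[s,t]$ and $\kappa_k[s,t]$. These are kernels on $(\R^2)^k$ that satisfy \eqref{eq:diagrams}.

Fix $r=100$ and let $r'$ be the conjugate exponent. For $h>0$, define
\[
\|\kappa\|_h=\text{the operator norm on $L^r$ of the kernel }\ e^{\diam(\x,\y)/\sqrt h}\,|\kappa(\x,\y)|.
\]
This norm is non-increasing in $h$ and is invariant under diffusive scaling. By the remark on diameters, \emph{the norm of a diagram is at most the product of the norms of its factors}. We shall often use Schur's test for a nonnegative kernel $T$:
\begin{equation}\label{eq:schur}
\|T\|_{L^r\to L^r}\le\Big(\sup_\x\int T\,\dd\y\Big)^{1/r'}\Big(\sup_\y\int T\,\dd\x\Big)^{1/r}.
\end{equation}
If $k=2$ and $B$ is a ball of radius $M\sqrt h$, then
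\begin{equation}\label{eq:avg}
h^{-2}\int_{B\times B}\int|\kappa(\x,\y)|\,\dd\y\,\dd\x\le C_M\|\kappa\|_h .
\end{equation}
Indeed, if $b$ is the center of $B$, then $1\le C_Me^{\diam(\x,\y)/\sqrt h}e^{-(|y_1-b|+|y_2-b|)/(2\sqrt h)}$ for $\x\in B\times B$, and H\"older's inequality applies.

The two quantities to be controlled are
\[
\fe(h)=\sup_s\|\kappa_1[s,s+h]-\hk_h\|_h,\qquad \fa(h)=\max_{2\le k\le4}\sup_s\|\kappa_k[s,s+h]\|_h .
\]
By the local limit theorem, \eqref{eq:rw} and \eqref{eq:schur}, $\fe(h)\to0$ as $hN\to\infty$, uniformly in $\eps$.

A kernel with $k=2$ is said to have \emph{mass} $\mu$ if $\int\kappa(x_1,x_2,y_1,y_2)\,\dd x_2\,\dd y_1\,\dd y_2=\mu$ for almost every $x_1$. By translation invariance,
\begin{equation}\label{eq:mass}
\kappa_2[s,t]\ \text{has mass}\ \alpha\,\fm\big(\lfloor tN\rfloor-\lfloor sN\rfloor\big).
\end{equation}

\subsection{Gap process}
For $\eps=0$, $Q_k^1$ is the transition matrix of $k$ walks in a common environment. Each coordinate is an annealed walk. The difference $Y$ of two coordinates is a Markov chain, the \emph{gap process}, and it is a martingale.

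\begin{lemma}\label{lem:gap}
The gap process has no finite closed set. For every $c>0$, its expectation $\mathbf E_y$ from $y$ satisfies
\[
\sup_y\sum_{j<n}\mathbf E_y\,e^{-c|Y_j|}\le C\sqrt n .
\]
\end{lemma}

\begin{proof}
No state is absorbing. Otherwise two conditionally independent steps would have a constant difference, which forces $K(0,\cdot)$ to be a point mass almost surely. The function $\chi(y)=(1+|y|^2)^{1/2}$ is strictly convex, so $b(y)=\mathbf E_y\chi(Y_1)-\chi(y)>0$ for every $y$. This excludes a finite closed set: consider a point of it that maximizes $\chi$.

As $|y|\to\infty$, the step from $y$ converges in law to the difference of two independent annealed steps. Since the Hessian of $\chi$ is at least $\chi^{-3}$, we get $b\ge c'\chi^{-3}$. Finally,
$\sum_{j<n}\mathbf E_yb(Y_j)=\mathbf E_y\chi(Y_n)-\chi(y)\le\mathbf E_y|Y_n-y|\le C\sqrt n$.
\end{proof}

\section{Second moment asymptotics}\label{sec:second}

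\begin{proposition}\label{pr:second}
\begin{enumerate}[(a)]
\item $0<N<\infty$ for small $\eps$, and $N\to\infty$.
\item There is a function $\fm_\infty$, the same for all families, such that $\alpha\,\fm(n)\to\fm_\infty(t)$ whenever $n/N\to t>0$.
\item For $0<h<1$, $\ \limsup_{\eps\to0}\sup_{1\le n\le hN}\fm(n)/n\le C/\log(1/h)$.
\end{enumerate}
\end{proposition}

\subsection{A generating function}
Let $D$ be the transition matrix of the difference of two independent $P$-walks, and let
\[
V(x,y)=\sum_u\kappa_2^1\big((x,0),(y+u,u)\big).
\]
By Lemma \ref{lem:decay}, $|V(x,y)|\le Ce^{-c(|x|+|y|)}$, and $V\to V_0$ in the corresponding weighted norm. Also $V(-x,-y)=V(x,y)$. The matrix $D+V$ is nonnegative, and
$\E[W_n(x)W_n(0)]=(D+V)^n1(x)$. For $\eps=0$ it is the transition matrix of the gap process, so $V_01=0$.

The functions
\[
\Sout(x)=\sum_yV(x,y),\qquad\Sin(y)=\sum_xV(x,y)
\]
are the covariance functions of the row sums and of the column sums of $A$. Neither vanishes identically, because $A$ is not conservative. Their Fourier transforms are nonnegative and real analytic, so
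\begin{equation}\label{eq:pos}
\langle\Sin,\Sout\rangle>0 .
\end{equation}

Put $\mathsf d(n)=\fm(n+1)-\fm(n)$. Since $D$ is doubly stochastic,
\[
\mathsf d(n)=\langle1,V(D+V)^n1\rangle,\qquad \mathsf d(n+1)-\mathsf d(n)=\langle\Sin,(D+V)^n\Sout\rangle .
\]
If $S$ is the covariance function of a centered stationary field $f$ independent of $A$, then $(D+V)S$ is that of $Af$. By Parseval's identity, $\mathsf d$ is therefore non-decreasing. Also $\mathsf d(0)=\sum_x\Sout(x)\ge0$. Thus $\fm$ is convex and non-decreasing, and
\[
\Phi(z)=(1-z)\sum_{n\ge0}z^n\,\mathsf d(n)
\]
is a power series with nonnegative coefficients. It satisfies $\Phi(z)\ge z\langle\Sin,\Sout\rangle$ for $z>0$.

\subsection{The effective coupling}
Write $z(1-zD)^{-1}(x,y)=\rr(z)-a_z(x-y)$, where
\[
\rr(z)=\sum_{n\ge0}z^{n+1}D^n(0,0),\qquad a_z(x)=\int_{[-\pi,\pi]^2}\frac{z\,(1-\cos k\cdot x)}{1-z\widehat D(k)}\frac{\dd k}{(2\pi)^2}.
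\]
We also write $a_z$ for convolution with this function. Since $1-\widehat D(k)\ge c|k|^2$, the definition makes sense at $z=1$, and for $\frac12\le z\le z'\le1$,
\begin{equation}\label{eq:az}
0\le a_z(x)\le C|x|^2,\qquad|a_z(x)-a_{z'}(x)|\le C|x|^2(1-z)^{1/2}.
\end{equation}
The function $a_1$ is the potential kernel of $D$. It satisfies $(D-1)a_1=\delta_0$ and tends to infinity \cite{Spi}. Let $\mathcal B$ be the Banach space of even functions on $\Z^2$ with $\sup_x|f(x)|/(1+|x|)^3<\infty$.

\begin{lemma}\label{lem:inv}
There is $z_0<1$ such that $1+a_zV$ has a uniformly bounded inverse on $\mathcal B$, for $z\in[z_0,1]$ and small $\eps$.
\end{lemma}

\begin{proof}
By \eqref{eq:az}, $a_zV$ is compact, and it converges in norm as $(\eps,z)\to(0,1)$. It suffices to prove injectivity at the limit. Suppose $f=-a_1*u$ with $u=V_0f$. Then $(D+V_0)f=f$, so $f$ is harmonic for the gap process. As $u$ is even and decays exponentially,
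\[
a_1*u(x)=\widehat u(0)\,a_1(x)+\int\frac{\widehat u(0)-\widehat u(k)}{1-\widehat D(k)}\cos(k\cdot x)\frac{\dd k}{(2\pi)^2}.
\]
The fraction is bounded, so the integral tends to zero as $|x|\to\infty$. Hence $f$ tends to $0$, to $+\infty$ or to $-\infty$. If $f\ne0$, then $f$ or $-f$ attains its maximum on a finite nonempty set. By harmonicity this set is closed, which contradicts Lemma \ref{lem:gap}.
\end{proof}

Define the \emph{effective coupling}
\begin{equation}\label{eq:tau}
\tau(z)=\langle1,V(1+a_zV)^{-1}1\rangle=\langle1,V1\rangle-\big\langle\Sin,(1+a_zV)^{-1}a_z\Sout\big\rangle .
\end{equation}
It is real analytic for $z<1$. Since $\Sout\to0$, we have $\tau\to0$ uniformly on $[z_0,1]$ as $\eps\to0$. By \eqref{eq:az},
\begin{equation}\label{eq:taureg}
|\tau(z)-\tau(z')|\le C(1-z)^{1/2}\qquad(z_0\le z\le z'\le1).
\end{equation}

\begin{proof}[Proof of Proposition \ref{pr:second}]
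The norm of $D+V$ on $\ell^\infty$ tends to one. So, for small $\eps$ and $z$ near $z_0$, the series $f=(1-z)\sum_nz^n(D+V)^n1$ converges in $\ell^\infty$. We have $\langle1,Vf\rangle=\Phi(z)$ and $(1-zD)f=1-z+zVf$. This gives $(1+a_zV)f=1+\rr\Phi$, whence $\Phi=(1+\rr\Phi)\tau$, that is,
\begin{equation}\label{eq:Phi}
\Phi(z)=\frac{\tau(z)}{1-\rr(z)\tau(z)} .
\end{equation}
For small $\eps$ we have $\rr\tau<1$ at $z_0$. Let $z_*$ be the first solution of $\rr\tau=1$ in $(z_0,1)$, with $z_*=1$ if there is none. By Pringsheim's theorem, a power series with nonnegative coefficients is singular at its radius of convergence. Hence $\Phi$ converges and satisfies \eqref{eq:Phi} on $[z_0,z_*)$.

Suppose that $z_*=1$. Then $0<\tau<1/\rr$ on $[z_0,1)$, so $\tau(1)=0$. Since $\rr$ grows logarithmically, \eqref{eq:taureg} and \eqref{eq:Phi} give $\Phi(z)\to0$ as $z\uparrow1$. This contradicts \eqref{eq:pos}. So $z_*<1$ and $\Phi$ blows up there. Therefore $z_*=e^{-1/N}$. As $\tau\to0$ uniformly, $z_*\to1$. This proves (a).

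The local limit theorem gives $D^n(0,0)\sim(4\pi n\sqrt{\det\Sigma})^{-1}$, uniformly in $\eps$. For fixed $\lambda>1$, it follows that
\[
\frac1{\tau(z_*)}=\rr(z_*)\sim\frac{\log N}{4\pi\sqrt{\det\Sigma_0}},\qquad \rr(z_*)-\rr(z_*^\lambda)\to\frac{\log\lambda}{4\pi\sqrt{\det\Sigma_0}} .
\]
By \eqref{eq:taureg}, $1/\tau(z_*^\lambda)$ and $1/\tau(1)$ differ from $1/\tau(z_*)$ by $O(N^{-1/2}\log^2N)$. Since $1/\Phi=1/\tau-\rr$, we obtain
\begin{equation}\label{eq:Philim}
\Phi(e^{-\lambda/N})\to\frac{4\pi\sqrt{\det\Sigma_0}}{\log\lambda},\qquad\log N\sim\frac{4\pi\sqrt{\det\Sigma_0}}{\tau(1)} .
\end{equation}
Thus the Laplace--Stieltjes transform of $t\mapsto\alpha\,\fm(\lfloor tN\rfloor)$ converges to $4\pi/(\lambda\log\lambda)$ for all $\lambda>1$. The continuity theorem gives a limit $\fm_\infty$ determined by this transform. It is convex, hence continuous on $(0,\infty)$, and (b) follows by monotonicity. Finally, for $n\le hN$,
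\[
\fm(n)/n\le\mathsf d(n)\le e\,\Phi(e^{-1/(hN)}),
\]
which gives (c).
\end{proof}

\section{Higher cumulants and change of scale}\label{sec:higher}

\subsection{The initial scale}
We first show that the cumulants of the stochastic matrix $K$ become small at large times.

\begin{lemma}\label{lem:initial}
Let $\eps=0$, $2\le k\le4$, $M\ge1$, and $\Delta=\diam(\x,\y-nv)$, where $nv$ is subtracted from each $y_i$. For all large $n$,
\[
\sup_\x\sum_\y e^{M\Delta/\sqrt n}|\kappa_k^n(\x,\y)|\le n^{-1/7},\qquad\sup_\y\sum_\x e^{M\Delta/\sqrt n}|\kappa_k^n(\x,\y)|\le n^5 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Localization.} We claim that
\begin{equation}\label{eq:loc}
|\kappa_k^n(\x,\y)|\le Cn\exp\{-c\min(\Delta^2/n,\Delta)\}.
\end{equation}
We may assume $R=\Delta/20\ge1$. In $K_{0,n}(x_i,y_i)$, replace each $K_j$ by $K_j^R$, and keep only the paths that stay within distance $R$ of $x_i+jv$ at every time $j$. The $L^1$ error is at most $Cne^{-cR}+Ce^{-c\min(R^2/n,R)}$. All variables lie in $[0,1]$, so the cumulant changes by at most a multiple of this.

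The new cumulant is zero. Indeed, if $|y_i-nv-x_i|>R$ for some $i$, that variable vanishes. Otherwise $\diam(\x)\ge18R$, and the points $x_i$ split into two groups at distance at least $6R$. The two groups of variables are then independent.

\emph{Step 2. Smooth test functions.} Put $Q=Q_k^1$ and $\Pi=P^{\otimes k}$. These Markov kernels have the same one-particle marginals, so $Q-\Pi$ annihilates affine functions. Lemma \ref{lem:decay} and a Taylor expansion give
\[
|(Q-\Pi)F(\x)|\le C\|\nabla^2F\|_\infty\sum_{i<j}e^{-c|x_i-x_j|}.
\]
From $Q^n-\Pi^n=\sum_{j<n}Q^j(Q-\Pi)\Pi^{n-1-j}$ and Lemma \ref{lem:gap}, we deduce
\begin{equation}\label{eq:smooth}
\|(Q^n-\Pi^n)F\|_\infty\le C\sqrt n\,\|\nabla^2F\|_\infty .
\end{equation}

\emph{Step 3. Total variation.} Let $|F|\le1$, $m=\lceil n^{2/3}\rceil$ and $\rho=\sqrt m\log n$. Let $\zeta\ge0$ be smooth, compactly supported and equal to one on the unit ball. Set $T(\x)=\sum_{i<j}\zeta((x_i-x_j)/\rho)$. If all the distances $|x_i-x_j|$ exceed $\rho$, then \eqref{eq:loc} at time $m$ makes every term of $Q^m-\Pi^m$ containing a higher cumulant smaller than any power of $1/n$. Hence
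\[
|(Q^m-\Pi^m)F|\le2T+C/n .
\]
By \eqref{eq:smooth} and \eqref{eq:rw},
\[
Q^{n-m}T\le C\rho^2/n+C\sqrt n/\rho^2,\qquad|(Q^{n-m}-\Pi^{n-m})\Pi^mF|\le C\sqrt n/m .
\]
Together these give $\|(Q^n-\Pi^n)F\|_\infty\le Cn^{-1/6}$. Now express $\kappa_k^n$ in terms of moments. It vanishes if all moments are replaced by those of independent walks. Therefore
$\sup_\x\sum_\y|\kappa_k^n|\le Cn^{-1/6}$.

\emph{Step 4. Weights.} For a large constant $B$, the region $\Delta>B\sqrt{n\log n}$ contributes at most $1/n$ to either sum, by \eqref{eq:loc}. Elsewhere the weight is $n^{o(1)}$. The first bound now follows from Step 3. For the second, the remaining sum has $O((n\log n)^4)$ terms and the cumulants are bounded.
\end{proof}

By Lemma \ref{lem:decay}, for each fixed large $n$ the same bounds, multiplied by two, hold for small $\eps$. Choose $M>2\|\Sigma_0^{-1/2}\|$ and apply \eqref{eq:schur}. Since $5/r<1/(7r')$, we get, for every $L\ge1$,
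\begin{equation}\label{eq:start}
\lim_{n_0\to\infty}\ \limsup_{\eps\to0}\ \sup_{n_0\le hN\le Ln_0}\fa(h)=0 .
\end{equation}

\subsection{The linearized change of scale}
Let $G_i$ be convolution with $\hk_i^{\otimes k}$, and let $G_0$ be the identity.

\begin{lemma}\label{lem:linear}
Let $L\ge16$ be an integer and $2\le k\le4$. Let $\kappa^{(1)},\dots,\kappa^{(L)}$ be kernels on $(\R^2)^k$ of finite norm, having masses $\mu_j$ if $k=2$. Then
\[
\sum_{j=1}^L\|G_{j-1}\kappa^{(j)}G_{L-j}\|_L\le CL^{-1/r}\max_j\|\kappa^{(j)}\|_1+C_L\mathbf 1_{\{k=2\}}\max_j|\mu_j| ,
\]
where $C$ does not depend on $L$.
\end{lemma}

\begin{proof}
Let $i+j=L-1$. Put $w(\x)=e^{-\diam(\x)/4}$ and $\widetilde\kappa=e^{\diam}|\kappa|$. Let $E_i$ be convolution with $i^{-k}e^{-|\z|/\sqrt i}$, and let $E_0$ be the identity. With $\Delta=\diam(\x,\y)$, we have
\[
\diam(\x',\y')\le\Delta+2|\x-\x'|+2|\y-\y'|,\qquad e^{\Delta/\sqrt L}|\kappa(\x,\y)|\le e^{-\Delta/4}\,w(\x)\,\widetilde\kappa(\x,\y)\,w(\y).
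\]
Also $G_i(\z)e^{2|\z|/\sqrt L}\le CE_i(\z)$. Thus the weighted kernel defining $\|G_i\kappa G_j\|_L$ is at most $CE_i\,w\,\widetilde\kappa\,w\,E_j$, with a factor $e^{-\Delta/4}$ to spare. The function $w$ decays exponentially away from a subspace of codimension $2(k-1)$. Hence $E_iw\le C(1+i)^{-(k-1)}$ as a function, and \eqref{eq:schur} gives
\begin{equation}\label{eq:lin1}
\|G_i\kappa G_j\|_L\le C(1+i)^{-(k-1)/r'}(1+j)^{-(k-1)/r}\,\|\kappa\|_1 .
\end{equation}
For $k\ge3$, the sum of these coefficients is $O(L^{-1/r})$.

Let $k=2$, and suppose first that $\kappa$ has mass zero. Put $\x^*=(x_1,x_1)$. In the integral defining $G_i\kappa G_j(\x',\y')$, we may replace the product of heat kernels by
\[
G_i(\x'-\x)\,G_j(\y-\y')-G_i(\x'-\x^*)\,G_j(\x^*-\y'),
\]
because the second term depends only on $x_1$. Let $m=\min(i,j)\ge10^4$. We have $|\x-\x^*|\le2\Delta$ and $|\y-\x^*|\le2\Delta$. By the mean value theorem, the difference is at most
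\[
C\,m^{-1/2}\,\Delta\, e^{12\Delta/\sqrt m}\;i^{-2}e^{-3|\x'-\x|/\sqrt i}\;j^{-2}e^{-3|\y-\y'|/\sqrt j}.
\]
The spare factor absorbs $\Delta e^{12\Delta/\sqrt m}$. So \eqref{eq:lin1} holds with an additional factor $(1+m)^{-1/2}$. For $m<10^4$ this is true after increasing $C$. Finally,
\[
\sum_{i+j=L-1}(1+i)^{-1/r'}(1+j)^{-1/r}(1+\min(i,j))^{-1/2}\le CL^{-1/r}.
\]
For general masses, subtract $\mu_j\kappa^*$ from $\kappa^{(j)}$, where $\kappa^*$ is a fixed kernel of mass one and finite norm.
\end{proof}

\subsection{Uniform bounds and universality of the covariance}

\begin{proposition}\label{pr:RG}
For every $\delta>0$ there are $n_0$ and $h_0>0$ such that, for small $\eps$,
\[
\fa(h)\le\delta\quad\text{and}\quad\fe(h)\le\delta\qquad\text{for all } n_0/N\le h\le h_0 .
\]
\end{proposition}

\begin{proof}
Fix $L$ such that $CL^{-1/r}\le1/4$ in Lemma \ref{lem:linear}. Apply \eqref{eq:diagrams} to $L$ intervals of length $h$, and suppose that $\fa(h),\fe(h)\le1$.

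Diagrams with at least two factors of order two or more contribute at most $C_L\fa(h)^2$. Every other diagram consists of one factor $\kappa_k$ and of factors $\kappa_1$. Replacing the latter by $\hk_h$ costs $C_L\fe(h)\fa(h)$. To what remains we apply Lemma \ref{lem:linear}, after a diffusive scaling that divides masses by $h$. By \eqref{eq:mass},
\begin{equation}\label{eq:rec}
\fa(Lh)\le\Big(\tfrac14+C_L\fe(h)+C_L\fa(h)\Big)\fa(h)+C_L\sup_{1\le n\le hN+1}\frac{\fm(n)}n .
\end{equation}
We may assume that $\delta\le1/(8C_L)$ and $\delta\le1$. Choose $n_0$ so that $\fe(h)\le\delta$ for $hN\ge n_0$, and $\fa(h)\le\delta$ for $n_0\le hN\le Ln_0$. This is possible by \eqref{eq:start}. By Proposition \ref{pr:second}(c), choose $h_0$ so that the last term in \eqref{eq:rec} is at most $\delta/2$ for $h\le h_0$. In this range, $\fa(h)\le\delta$ implies $\fa(Lh)\le\delta$, and we conclude by induction.
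\end{proof}

Cutting an interval into boundedly many pieces of length at most $h_0$, we deduce that for every $T$,
\begin{equation}\label{eq:Qbound}
\|Q_k[s,t]\|_{L^r\to L^r}\le C_T\qquad(n_0/N\le t-s\le T,\ k\le4).
\end{equation}

\begin{proposition}\label{pr:compare}
Consider two families satisfying Assumption \ref{ass}, indexed by the same sequence, each rescaled by its own critical time. For all small $h>0$, their second cumulants satisfy
\[
\mathfrak b(h):=\limsup_{\eps\to0}\ \sup_s\|\kappa_2[s,s+h]-\kappa_2'[s,s+h]\|_h=0 .
\]
\end{proposition}

\begin{proof}
Subtract the expansions \eqref{eq:diagrams} of the two families, with $L$ as above. In the limit, each $\kappa_1$ may be replaced by $\hk_h$. By \eqref{eq:mass} and Proposition \ref{pr:second}(b), the mass of $\kappa_2-\kappa_2'$ tends to zero. So Lemma \ref{lem:linear} bounds the difference of the linear terms by $\mathfrak b(h)/4$. The other diagrams are products with at least two factors $\kappa_2$, and they differ by at most $C_L\delta\,\mathfrak b(h)$. For small $\delta$ and $h\le h_0$, we get $\mathfrak b(Lh)\le\mathfrak b(h)/2$. Therefore $\mathfrak b(h)\le2^{-n}\mathfrak b(L^{-n}h)\le2^{1-n}\delta$ for every $n$.
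\end{proof}

\section{Convergence of finite-dimensional distributions}\label{sec:fdd}

\subsection{A fourth moment estimate}
We need to know that the fourth moment gives little weight to double collisions. Set
\[
w_h(\x)=\exp\Big\{-\frac{|x_1-x_2|+|x_3-x_4|}{4\sqrt h}\Big\}.
\]

\begin{lemma}\label{lem:morrey}
Let $0\le s<T$, let $\phi\ge0$ be bounded with compact support, and put $U_t=\phi^{\otimes4}Q_4[s,t]$. For small $h$,
\[
\mathfrak u(h):=\limsup_{\eps\to0}\ \sup_{s+h\le t\le T}\|U_tw_h\|_{r'}\le Ch^{9/5}.
\]
\end{lemma}

\begin{proof}
For every partition $\pi$ of $\{1,\dots,4\}$,
\begin{equation}\label{eq:wratio}
\frac{w_h(\y)}{w_h(\x)}\le\exp\Big\{\frac1{4\sqrt h}\sum_i|x_i-y_i|\Big\}\le\prod_{B\in\pi}e^{\diam(\x_B,\y_B)/\sqrt h}.
\end{equation}
Let $L\ge4$ be a new large constant. For $t\ge s+2h$,
\[
\|U_tw_{h/L}\|_{r'}\le\|U_{t-h}w_h\|_{r'}\ \big\|w_h^{-1}\,Q_4[t-h,t]\,w_{h/L}\big\|_{L^r\to L^r}.
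\]
Expand $Q_4$ in cumulants. By \eqref{eq:wratio}, the part $Q_4-\hk_h^{\otimes4}$ contributes at most $C(\fa(h)+\fe(h))$ to the last norm. The heat kernel contributes a kernel bounded by
\[
Ch^{-4}e^{-|\x-\y|/\sqrt h}\,w_{h/L}(\y)^{1/2}.
\]
Its integrals in $\y$ are $O(L^{-2})$ and its integrals in $\x$ are $O(1)$. By \eqref{eq:schur}, its norm is at most $CL^{-2/r'}$. As $2/r'>9/5$, we can choose $L$, and then $h_1$ by Proposition \ref{pr:RG}, so that the total is at most $L^{-9/5}$ for $h\le h_1$ and small $\eps$.

For $s+h/L\le t\le s+2h$, we use $w_{h/L}\le w_{2h}$ and \eqref{eq:wratio} to get
\[
\|U_tw_{h/L}\|_{r'}\le C\|\phi^{\otimes4}w_{2h}\|_{r'}\le Ch^{2/r'}.
\]
Hence $\mathfrak u(h/L)\le\max\{L^{-9/5}\mathfrak u(h),\,Ch^{2/r'}\}$ for $h\le h_1$. Since $\mathfrak u$ is bounded by \eqref{eq:Qbound}, iteration proves the claim.
\end{proof}

\subsection{Exchange of time blocks}

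\begin{proposition}\label{pr:lindeberg}
Take two families as in Proposition \ref{pr:compare}. Fix finitely many times $s_a<t_a$ in $[0,T]$ and nonnegative $\phi_a,\psi_a\in C_c(\R^2)$. For every $F\in C_b^3$,
\[
\E F\big((\cZ^\eps_{s_a,t_a}(\phi_a,\psi_a))_a\big)-\E F\big((\cZ'^{\,\eps}_{s_a,t_a}(\phi_a,\psi_a))_a\big)\to0 .
\]
\end{proposition}

\begin{proof}
Take the two flows independent. For small $h$, cut $[0,T]$ into $O(1/h)$ blocks with lengths in $[h,2h]$, so that all $s_a,t_a$ are endpoints. Starting from the second flow, replace its blocks by those of the first, from left to right.

Consider the exchange of a block $J$. Only coordinates with $J\subset[s_a,t_a]$ are affected. Such a coordinate has the form $\langle u_a,\mathcal Tu_a'\rangle$, where $\mathcal T$ is $\cA_J$ or $\cA_J'$. The nonnegative function $u_a$ is $\phi_a$ evolved by the earlier blocks, and $u_a'$ is $\psi_a$ evolved backwards by the later blocks. Write
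\[
\langle u_a,\mathcal Tu_a'\rangle=\langle u_a,\hk_{|J|}u_a'\rangle+\langle u_a,(\E\mathcal T-\hk_{|J|})u_a'\rangle+Y_a,\qquad Y_a=\langle u_a,(\mathcal T-\E\mathcal T)u_a'\rangle .
\]
The middle term tends to zero in $L^1$, because $\fe(|J|)\to0$, and we discard it. Expand $F$ to second order in $Y=(Y_a)$, conditionally on all other blocks. The terms of order zero agree for the two choices of $\mathcal T$, and the terms of order one have mean zero. The expected terms of order two differ by at most
\[
C\sum_{a,b}\big\|\E[u_a\otimes u_b]\big\|_{r'}\ \big\|\kappa_2[J]-\kappa_2'[J]\big\|_{|J|}\ \big\|\E[u_a'\otimes u_b']\big\|_r .
\]
The outer norms are bounded by \eqref{eq:Qbound}. So this tends to zero by Proposition \ref{pr:compare}.

It remains to bound $\E|Y_a|^3$. The fourth moment kernel of $\mathcal T-\E\mathcal T$ is $\kappa_4$ plus three tensor products of two copies of $\kappa_2$. The functions $\E u_a^{\otimes4}$ and $\E (u_a')^{\otimes4}$ are symmetric, so the three pairings contribute equally. The exponential weights in the norms dominate $1/w_h(\x)$. Therefore
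\[
\E Y_a^4\le C\big\|w_h\,\E u_a^{\otimes4}\big\|_{r'}\ \big\|\E (u_a')^{\otimes4}\big\|_r .
\]
By Lemma \ref{lem:morrey} and \eqref{eq:Qbound}, the upper limit of this is at most $Ch^{9/5}$. When $J$ starts at $s_a$, we have $u_a=\phi_a$ and the same bound is immediate. Hence $\limsup_\eps\E|Y_a|^3\le Ch^{27/20}$. Summing over blocks, the upper limit of the total error is at most $Ch^{7/20}$. Let $h\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:critical}}
We use the following result \cite[Theorem 1.1]{CSZ}. Consider the polymer built from the simple random walk $S$ on $\Z^2$ and i.i.d.\ weights $1\pm\sigma_n$ with equally likely signs. Put $R_n=\sum_{j=1}^n\mathsf P(S_{2j}=0)$, and suppose that
\[
\sigma_n^2R_n=1+\frac{\vartheta+o(1)}{\log n}.
\]
Then its partition functions, diffusively rescaled with time unit $n$, converge in finite-dimensional distributions to the SHF with parameter $\vartheta$.

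Two steps of this polymer form a linear flow on the even sublattice, which is a copy of $\Z^2$. As $\sigma_n\to0$, these flows satisfy Assumption \ref{ass} with a deterministic $K$. Choose $\sigma_n$ by
\[
\sigma_n^2\sum_{j\ge1}e^{-j/n}\,\mathsf P(S_{2j}=0)=1 .
\]
Expanding the second moment over collision times gives a renewal series. It shows that $\fm$ grows at rate $1/n$ per single step, so $N=n/2$. Since $\mathsf P(S_{2j}=0)=1/(\pi j)+O(j^{-2})$, the last sum equals $R_n-\gamma_E/\pi+o(1)$. Thus $\vartheta=\gamma_E$, and the fields \eqref{eq:field} of the polymer converge to $\cZ$. (Identifying the sublattice with $\Z^2$ composes $\Sigma^{-1/2}$ with a fixed isometry, which affects none of our estimates.)

Proposition \ref{pr:lindeberg} transfers this convergence to any family, for nonnegative test functions with compact support. Linearity and truncation in $L^1(\P)$ give the general case. The claims on $N$ are Proposition \ref{pr:second}(a). \qed

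\section{Non-critical regimes}\label{sec:off}

\subsection{Upper bound}
We use the following consequence of \cite[Theorem 1.1]{BCT}. For every fixed $M$, uniformly over probability densities $\phi$ supported in the ball of radius $M\sqrt T$,
\begin{equation}\label{eq:BCT}
\E\big[\cZ_{0,T}(\phi,1)^{1/2}\big]\to0\qquad(T\to\infty).
\end{equation}

\begin{lemma}\label{lem:upper}
There is $T\ge1$ with the following property for small $\eps$. If $\ell=\lfloor TN\rfloor$ and $\nu$ is a probability measure on a lattice square of side $\lceil\sqrt\ell\,\rceil$, then
\[
\E\big[(\nu A_{0,2j\ell}1)^{1/2}\big]\le2^{-j}\qquad(j\ge0).
\]
\end{lemma}

\begin{proof}
Tile $\Z^2$ with such squares $B$. It suffices to prove that, uniformly in $\nu$,
\begin{equation}\label{eq:fin}
\sum_B\E\big[(\nu A_{0,2\ell}\mathbf 1_B)^{1/2}\big]\le\tfrac12 .
\end{equation}
The lemma then follows from subadditivity of the square root, by conditioning at the multiples of $2\ell$.

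By Jensen's inequality, each term in \eqref{eq:fin} is at most $(\nu P^{2\ell}\mathbf 1_B)^{1/2}$. By \eqref{eq:rw}, all but a fixed number of squares, independent of $T$ and $\nu$, contribute at most $1/4$ in total. Averaging only over the first $\ell$ steps, each term is also at most $\E[(\nu P^\ell A_{\ell,2\ell}1)^{1/2}]$. After a translation, $\nu P^\ell(x)\le C\ell^{-1}e^{-|x|/\sqrt\ell}$. So each term is at most
\[
C\,\E\big[\cZ^\eps_{0,T}(\phi_T,1)^{1/2}\big],\qquad\phi_T(\xi)=T^{-1}e^{-c|\xi|/\sqrt T},
\]
with constants independent of $T$. The first moments are bounded. Hence Theorem \ref{thm:critical} shows that this expectation converges to the one for $\cZ$. That limit tends to zero as $T\to\infty$, by \eqref{eq:BCT} and truncation of $\phi_T$. This proves \eqref{eq:fin} for large $T$.
\end{proof}

\subsection{Lower bound}
We build an oriented percolation process in which each reached site carries a profile of small energy. The energy prevents the profile from concentrating as it moves from one block to the next.

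\begin{lemma}\label{lem:lower}
For every $\eta>0$ there are $C>0$ and an arbitrarily small $h>0$ such that the following holds for small $\eps$. If $B_0$ is the ball of radius $\sqrt h$ about the origin, then for all even $i\ge2$,
\[
\P\big(\cZ^\eps_{0,ih}(\mathbf 1_{B_0},\mathbf 1_{B_0})\ge he^{-Ci}\big)\ge1-\eta .
\]
\end{lemma}

\begin{proof}
We shall choose $M$ large and then $\delta$ small. Take $h$ such that $\fa(h)\le\delta$ for small $\eps$. For $z\in\Z$, let $B_z$ be $B_0$ translated by $zM\sqrt h\,e_1$.

\emph{Step 1. Energy.} Put $\Theta_i=|\kappa_2[ih,(i+1)h]|$, and define deterministic functions on $(\R^2)^2$ by
\[
\Psi_i=\sum_{n\ge1}\delta^{-n/2}\,\Theta_i\Theta_{i+1}\cdots\Theta_{i+n-1}1 .
\]
The product of $n$ kernels has norm at most $\delta^n$. With \eqref{eq:avg}, this gives
\begin{equation}\label{eq:Psi}
\Theta_i(1+\Psi_{i+1})=\sqrt\delta\,\Psi_i,\qquad h^{-2}\int_{B_z\times B_z}\Psi_i\le C\sqrt\delta .
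\end{equation}
Call a probability density $\nu$ on $B_z$ \emph{regular at level $i$} if $\langle\nu^{\otimes2},\Psi_i\rangle\le1$. The uniform density on $B_0$ is regular at level $0$.

\emph{Step 2. One block.} Let $\nu$ be regular at level $i$. For either sign, let $\nu'$ be the restriction of $\nu\cA_{ih,(i+1)h}$ to $B_{z\pm1}$. Set $m=e^{-M^2}$. By the local limit theorem, the mass of $\nu'$ has mean at least $m$. Its variance is at most $\langle\nu^{\otimes2},\Theta_i1\rangle\le\sqrt\delta$. Since $\kappa_1\le C/h$ pointwise, \eqref{eq:Psi} also gives
\[
\E\langle(\nu')^{\otimes2},\Psi_{i+1}\rangle\le Ch^{-2}\int_{B_{z\pm1}\times B_{z\pm1}}\Psi_{i+1}+\langle\nu^{\otimes2},\Theta_i\Psi_{i+1}\rangle\le C\sqrt\delta .
\]
Define $\widetilde\nu\le\nu'$ by replacing each $A_n$ with $A_n^R$, where $R=N^{1/4}$, and keeping only the paths whose rescaled position stays within $10M\sqrt h$ of the center of $B_z$. By the invariance principle and locality, the expected loss of mass is at most $m^3$ for large $M$ and small $\eps$.

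Say that the step \emph{succeeds} if $\widetilde\nu$ has mass at least $m/2$ and its normalization is regular at level $i+1$. It succeeds whenever $\nu'$ has mass at least $3m/4$, the loss is at most $m/4$, and $\langle(\nu')^{\otimes2},\Psi_{i+1}\rangle\le m^2/4$. By the inequalities of Markov and Chebyshev, it fails with probability at most
\[
4m^2+C\sqrt\delta/m^2 ,
\]
which can be made arbitrarily small.

\emph{Step 3. Percolation.} Consider the sites $(i,z)$ with $i+z$ even. The origin is reached and carries the uniform density. A reached site is \emph{open} if both of its steps succeed, and unreached sites are declared open. A site is \emph{reached} if it is a child $(i+1,z\pm1)$ of an open reached site. It then inherits the normalized $\widetilde\nu$ of its leftmost such parent.

Condition on the environment before time $ih$. The states of two sets of sites at level $i$ at distance greater than $21$ are then independent, since they use distant rows of the matrices $A_n^R$. Apply the domination theorem of \cite{LSS} level by level. It shows that the open sites dominate Bernoulli percolation with density as close to one as we wish. By the contour argument for oriented percolation \cite{Dur}, each site $(i,0)$ with $i$ even is reached with probability at least $1-\eta$. On that event, $\cZ^\eps_{0,ih}(\mathbf 1_{B_0},\mathbf 1_{B_0})\ge\pi h(m/2)^i$.
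\end{proof}

\subsection{Proof of Theorem \ref{thm:off} and Corollary \ref{cor:all}}

\begin{proof}[Proof of Theorem \ref{thm:off}]
For (a), apply \eqref{eq:avg} with $h=n/N$. It bounds the variance of $\overline W_n$ by $C\fa(h)$, which tends to zero by Proposition \ref{pr:RG}.

For (b), note that $(\nu A_{0,n}1)^{1/2}$ is a supermartingale. Lemma \ref{lem:upper} therefore gives the bound for $W_n(0)$. The ball of radius $\sqrt n$ is covered by $O(n/N)$ squares. Subadditivity gives the bound for $\overline W_n$, after reducing $c$.

For (c), take $h$ in Lemma \ref{lem:lower} so small that the cells meeting $B_0$ belong to sites with $|x|\le\sqrt N$. Let $\mathcal W_n=\sum_{|x|\le\sqrt N}W_n(x)$. Let $i$ be the least even integer with $n'=\lfloor ihN\rfloor\ge n$. With probability at least $1-\eta$, we have $\alpha\mathcal W_{n'}\ge he^{-Ci}$. Since $\mathcal W$ is a nonnegative martingale, $\P(\mathcal W_{n'}>\mathcal W_n/\eta)\le\eta$. Finally $\overline W_n\ge c\mathcal W_n/n$ and $i\le Cn/N$. These bounds give (c), with $2\eta$ in place of $\eta$.
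\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
The flows $A^\eps=(1-\eps)P+\eps A$ satisfy Assumption \ref{ass} with $K=P$. Independently for each $n$, let $B_n=A_n$ with probability $\eps$, and $B_n=P$ otherwise. Given these coin tosses, $B_1\cdots B_n$ is a conditional expectation of $A_1\cdots A_n$. Given the matrices $A_j$, the mean of $B_1\cdots B_n$ is $A_1^\eps\cdots A_n^\eps$. Two applications of Jensen's inequality yield
\[
\E\big[W^A_n(0)^{1/2}\big]\le\E\big[W^B_n(0)^{1/2}\big]\le\E\big[W^{A^\eps}_n(0)^{1/2}\big].
\]
Now apply Theorem \ref{thm:off}(b) for one small value of $\eps$.
\end{proof}

\section{Proof of Theorems \ref{thm:rwre} and \ref{thm:avg}}\label{sec:rw}

\begin{proof}[Proof of Theorem \ref{thm:rwre}]
For small $\theta$, the matrices $A^\theta$ are local with common constants, as one sees by tilting $K^R$. Their moments converge to those of $K$. So Assumption \ref{ass} holds along non-conservative tilts.

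\emph{Step 1. Rate functions.} By \eqref{eq:tilt},
\[
\mathsf P^\omega(|X_n-nv_\theta|\le\delta n)\le e^{-nI_a(v_\theta)+|\theta|\delta n}\,W_n(0).
\]
Theorem \ref{thm:off}(b) and the Borel--Cantelli lemma give the lower bound in (a). Corollary \ref{cor:all} gives (b) in the same way.

For the upper bound, take $\eta=1/2$ in Lemma \ref{lem:lower}. With probability at least $1/2$, its event occurs for infinitely many $i$. It involves finitely many starting points, and endpoints at distance $O(\sqrt{N_\theta})$ from $nv_\theta$. By translation invariance, the event
\[
\mathcal G=\{I_q(v_\theta)\le I_a(v_\theta)+C/N_\theta\}
\]
has probability $\rho>0$, for a constant $C$ independent of $\theta$. Given $K_1,\dots,K_n$, pick $y$ with $K_{0,n}(0,y)>0$. If $\mathcal G$ holds for the walk started from $y$ at time $n$, then it holds for the original walk. Hence $\P(\mathcal G\mid K_1,\dots,K_n)\ge\rho$ for all $n$. L\'evy's zero-one law gives $\P(\mathcal G)=1$.

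\emph{Step 2. The two covariance functions.} Let $\theta=\beta e$. Expand the row sums and column sums of $A^\theta$ in powers of $\beta$. By the definitions of $p$ and $q$, and by Lemma \ref{lem:decay},
\[
\Sout=\beta^{2p}\big(s^{\rm out}+O(\beta)\big),\qquad\Sin=\beta^{2q}\big(s^{\rm in}+O(\beta)\big)
\]
in an exponentially weighted norm. Here $s^{\rm out}$ and $s^{\rm in}$ are nonzero covariance functions. Thus $A^\theta$ is not conservative for small $\beta>0$. As in \eqref{eq:pos}, $\langle s^{\rm in},s^{\rm out}\rangle>0$.

\emph{Step 3. The direct term.} We claim that $\langle1,V1\rangle=O(\beta^{2p+2q})$. For small complex numbers with $a_1+a_2=b_1+b_2$, consider
\[
F=\sum\Cov\big(K(x_1,y_1),K(x_2,y_2)\big)\exp\Big\{\sum_{i=1,2}(b_i\,e\cdot y_i-a_i\,e\cdot x_i)\Big\}.
\]
The summand is invariant under simultaneous translation of the four points, and the sum is over orbits. So $F$ is holomorphic near the origin of a three-dimensional space. We have $\langle1,V1\rangle=e^{-2\Lambda(\theta)}F$ at the point where all four variables equal $\beta$.

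Choose representatives with $x_1=0$ and use $(b_1,b_2,a_2)$ as coordinates. Summing first over $y_1$ shows that $b_1^p$ divides $F$. By symmetry, so does $b_2^p$. Choosing $y_1=0$ or $y_2=0$ shows likewise that $a_1^q$ and $a_2^q$ divide $F$. These four linear forms are pairwise non-proportional. By unique factorization, $(a_1a_2)^q(b_1b_2)^p$ divides $F$. This proves the claim.

\emph{Step 4. Conclusion.} By \eqref{eq:tau} and Steps 2 and 3, $\beta^{-2p-2q}\tau(z)$ has a finite limit $\Gamma_z$, which is continuous in $z\in[z_0,1]$. For fixed $z<1$, \eqref{eq:Phi} shows that $\beta^{-2p-2q}\Phi(z)$ has the same limit. As $\Phi(z)\ge z\langle\Sin,\Sout\rangle$, we get $\Gamma_z\ge z\langle s^{\rm in},s^{\rm out}\rangle$. Hence $\Gamma(e):=\Gamma_1>0$, and (c) follows from \eqref{eq:Philim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:avg}]
Let $\eta_t$ be the averaging process started from $\eta_0(x)=e^{-\theta\cdot x}$. Put $\nabla_if(x)=f(x+e_i)-f(x)$ and $\nabla_j^*f(x)=f(x)-f(x-e_j)$, and set
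\[
y_i(t)=e^{-2t\Lambda(\theta)}\,\E\big[(\nabla_i\eta_t(0))^2\big].
\]
When the edge $\{x,x+e_i\}$ rings, the sum $\sum_ue^{\theta\cdot u}f(u)$ associated with a profile $f$ changes by $-\frac12e^{\theta\cdot x}(e^{\theta_i}-1)\nabla_if(x)$. Compute the covariations of the martingales $W_t(x)$ and use translation invariance. This gives, in continuous time,
\begin{equation}\label{eq:mprime}
\fm'(t)=\tfrac14\sum_i(e^{\theta_i}-1)^2\,y_i(t).
\end{equation}
In particular $\fm(1)>0$, so $A^\theta$ is not conservative. It is local for every $\theta$ by Section \ref{sec:avg}. Since $v_\theta=(\sinh\theta_1,\sinh\theta_2)$ ranges over $\R^2$, Theorem \ref{thm:rwre}(b) gives $I_q>I_a$ away from the origin.

Let $\pp_t$ be the annealed kernel, and let $\overline\omega(x,j)$ be the compensated clock of the edge $\{x,x+e_j\}$. The mild equation for the process is
\[
\eta_t(u)=e^{-\theta\cdot u+t\Lambda(\theta)}+\frac12\sum_{x,j}\int_0^t\nabla_j^*\pp_{t-s}(u-x)\,\nabla_j\eta_{s-}(x)\,\dd\overline\omega_s(x,j).
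\]
We have $\E(\nabla_j\eta_s(x))^2=e^{-2\theta\cdot x+2s\Lambda(\theta)}y_j(s)$. The It\^o isometry therefore yields the renewal equation
\[
y_i(t)=(e^{-\theta_i}-1)^2+\sum_j\int_0^th_{ij}(t-s)\,y_j(s)\,\dd s,\qquad h_{ij}(t)=\tfrac14\sum_x\big(e^{\theta\cdot x-t\Lambda(\theta)}\,\nabla_i\nabla_j^*\pp_t(x)\big)^2 .
\]
By Plancherel's formula, the Laplace transform of $h_{ij}$ is $e^{\theta_j-\theta_i}H_{ij}(\lambda)$. This matrix has positive entries and is conjugate to $H(\lambda)$. So the Laplace transform of \eqref{eq:mprime} is finite exactly when the largest eigenvalue of $H(\lambda)$ is less than one. That eigenvalue decreases strictly from $\infty$ to $0$ on $(0,\infty)$. This identifies $1/N_\theta$.

Now let $\theta\to0$ and $\lambda=1/N_\theta\to0$. Put $\delta_i=\cosh\theta_i-1$ and $c_i=1-\cos k_i$. Expanding the numerator in \eqref{eq:H} gives
\[
H=\varrho\,\delta\delta^{\mathsf T}+H^0+o(1),\qquad\varrho\sim\frac{\log N_\theta}{4\pi},\qquad H^0_{ij}=\int\frac{c_ic_j}{2(c_1+c_2)}\frac{\dd k}{(2\pi)^2}.
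\]
The rows of $H^0$ sum to $1/2$. We have $c_1c_2=c_1+c_2-(1-\cos k_1\cos k_2)$, and the potential kernel of the simple random walk equals $4/\pi$ at $(1,1)$ \cite{Spi}. Hence $H^0_{12}=\frac12-\frac1\pi$. So $H^0$ has eigenvalue $\frac12$ on $(1,1)$ and eigenvalue $\frac2\pi-\frac12$ on $(1,-1)$.

The condition that $H$ have eigenvalue one now reads $\varrho\,\delta^{\mathsf T}(1-H^0)^{-1}\delta\to1$. Finally,
\[
\delta=\frac{|\theta|^2}4\big((1,1)+\cos(2\varphi)\,(1,-1)\big)+O(|\theta|^4),\qquad\text{so}\qquad\delta^{\mathsf T}(1-H^0)^{-1}\delta\sim\frac{|\theta|^4}4\,\sigma(\varphi).
\]
This proves \eqref{eq:avgN}.
\end{proof}

\end{document}
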